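\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\qi}{qi}

\begin{document}
\title[Interpolation sets and the dichotomy problem]
{Interpolation sets, approximate squares and the dichotomy problem on a discrete Abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

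\begin{abstract}
We solve the dichotomy problem for discrete Abelian groups: every subset of such a group is either a Sidon set or a set of analyticity. The proof localizes the failure of interpolation on finite sets, and shows that these sets either yield to a random product construction or contain an approximate form of a large square.

For every non-Sidon set $E$ we obtain the following:
\begin{itemize}
\item[--] the supremum of $\|e^{if}\|_{A(T)}$, over finite $T\subseteq E$ and real $f$ with $\|f\|_{A(T)}\le r$, is at least $e^{cr}$, where $c>0$ is an absolute constant;
\item[--] every function that operates on $A(E)$ or on $B(E)$ is real-analytic near the origin.
\end{itemize}
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete Abelian group and $G$ its compact dual. This paper deals with the algebras $A(E)$ and $B(E)$ obtained by restricting the Fourier algebra $A(\Gamma)$ and the Fourier--Stieltjes algebra $B(\Gamma)$ to a set $E\subseteq\Gamma$. One always has
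\[A(E)\subseteq c_0(E)\qquad\text{and}\qquad B(E)\subseteq\ell_\infty(E).\]
If either inclusion is an equality then so is the other, and $E$ is called a $B(\Gamma)$-interpolation set, or a \emph{Sidon set}.

A function $F\colon[-1,1]\to\C$ \emph{operates} on one of these algebras if $F\circ f$ belongs to the algebra whenever $f$ does and has values in $[-1,1]$. When $E$ is a Sidon set, all continuous functions vanishing at $0$ operate on $A(E)$. At the other extreme, $E$ is a \emph{set of analyticity} if every function operating on $A(E)$ is real-analytic near $0$. The \emph{dichotomy problem}, which goes back to the work of Katznelson around 1960, asks whether every set is of one of these two kinds; see \cite{GM} and \cite{KK}. We know of no solution in the literature, even for $\Gamma=\Z$. The results closest to ours are the following.
\medskip

{\sc Sets with arithmetic structure.} Katznelson \cite{K58} proved the converse of the Wiener--L\'evy theorem on the circle. Helson, Kahane, Katznelson and Rudin \cite{HKKR} extended it to other groups, and showed in particular that an infinite $\Gamma$ is itself a set of analyticity. These proofs rest on the exponential growth of the norms $\|e^{if}\|$ for real $f$. The tensor algebra method of Varopoulos \cite{V} gives the same growth for sets containing \emph{large squares}, that is, sums $B+B'$ with $|B|=|B'|=n$ and $|B+B'|=n^2$ for every $n$. Bourgain \cite{B86} later solved the dichotomy problem for restrictions of the tensor algebra $c_0\hat\otimes c_0$.
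\medskip

{\sc Random sets.} Katznelson and Malliavin \cite{KM} verified the dichotomy almost surely for a class of random sets. Kahane and Katznelson \cite{KK} did so for random sets of integers.
\medskip

{\sc Arbitrary non-Sidon sets.} Here it was known that sufficiently singular functions cannot operate, the basic example being Katznelson's square root theorem \cite{K60}. Pisier \cite{P} characterized Sidon sets arithmetically, and Bourgain \cite{B85} gave a second proof. Bourgain and Milman \cite{BM} established a different dichotomy: if $E$ is not a Sidon set, then the continuous functions with spectrum in $E$ form a space without finite cotype.

We prove in Section 6 that exponential growth takes place on \emph{every} non-Sidon set, at a rate that depends neither on the set nor on the group. The dichotomy follows.
\medskip

{\sc Outline.} Our plan has a parallel in the work of Filali and Galindo \cite{FG} on quotients of function spaces. They distribute the failure of interpolation over many disjoint pieces and then assemble the pieces in a single function. For the Fourier--Stieltjes algebra they certify the failure on each piece by means of large squares, following Chou \cite{C}. In \cite{FG} the pieces can be built to order. Here they have to be found inside a given set, which need not contain any large square.

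We therefore weaken the notion of square. Section 2 extracts suitable finite pieces from a non-Sidon set. In Section 3 we show that random products give exponential growth on such a piece, unless its exponential moments are nearly Gaussian. Section 4 defines approximate squares and shows that they too give exponential growth. The main step is in Section 5, where nearly Gaussian moments are shown to force an approximate square. The pieces are assembled in Section 6.

The argument of Section 5 is modelled on the principle that a coarse threshold has a local cause, due to Friedgut and Bourgain \cite{F}, and extended to events of small probability by Keevash, Lifshitz, Long and Minzer \cite{KLLM}. The elementary case we need is proved directly.

\subsection{The restriction algebras}
For a finite set $T\subset\Gamma$, let $\Pol_T$ be the space of polynomials $P=\sum_{a\in T}\widehat P(a)\,a$ on $G$. By duality,
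\begin{equation}\label{dual}
\|f\|_{A(T)}=\sup\Big\{\Big|\sum_{a\in T}f(a)\widehat P(a)\Big|\colon P\in\Pol_T,\ \|P\|_\infty\le1\Big\}.
\end{equation}
Thus $A(T)$ is a unital Banach algebra with isometric conjugation, in which the functions $a\mapsto a(y)$, $y\in G$, have norm one. If $T\subseteq E$, restriction from $B(E)$ to $A(T)$ is contractive. We put
\[N_T(r)=\sup\{\|e^{if}\|_{A(T)}\colon f\text{ real},\ \|f\|_{A(T)}\le r\}.\]
This function is non-decreasing, $N_T(r)\le e^r$, and
\begin{equation}\label{submult}
N_T(r+r')\le N_T(r)N_T(r').
\end{equation}
For infinite $E$, $N_E(r)$ is the supremum of $N_T(r)$ over the finite sets $T\subset E$.

\subsection{Quasi-independent sets}
A \emph{relation} in a finite set $B$ is a vector $z\in\{-1,0,1\}^B$ with $\sum_{a\in B}z_aa=0$. The set $B$ is \emph{quasi-independent} if its only relation is $z=0$. We write $\qi(B)$ for the largest cardinality of a quasi-independent subset of $B$. Recall that $E$ is a Sidon set exactly when $\sum|\widehat P(a)|\le S\|P\|_\infty$ for some $S$ and all polynomials $P$ with spectrum in $E$. Two classical results will be used; both may be found in \cite{GH}.

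\begin{theorem}[Pisier \cite{P}]\label{pisier}
If $0\notin E$ and there is $K$ such that $|B|\le K\qi(B)$ for every finite $B\subseteq E$, then $E$ is a Sidon set.
\end{theorem}

\begin{theorem}[Rudin's inequality]\label{rudin}
There is an absolute constant $C$ such that $\|\sum_{a\in B}a\|_p\le C\sqrt{p|B|}$ for every finite quasi-independent set $B$ and every $p\ge2$.
\end{theorem}

\subsection{Some notation}
Both $\Gamma$ and $G$ are written additively, but a sum of characters inside a norm or an integral is the corresponding function on $G$. Integrals over $G$ refer to Haar probability measure, and $C$ denotes absolute constants that may change from line to line. If $\phi\colon T\to\C$ and $P\in\Pol_T$, then $\phi\cdot P=\sum\phi(a)\widehat P(a)a$. We recall the majorant property, which follows by expanding the norm:
\begin{equation}\label{major}
\|P\|_p\le\|Q\|_p\quad\text{if $|\widehat P|\le\widehat Q$ and $p$ is an even integer.}
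\end{equation}

All probability measures on $\Gamma$ will have finite support. The \emph{size} of such a measure $\nu$ is $\log|\operatorname{supp}\nu|$. We write
\[\nu_a(\gamma)=\nu(\gamma-a)\qquad\text{and}\qquad[\nu,\nu']=\sum_{\gamma\in\Gamma}\sqrt{\nu(\gamma)\nu'(\gamma)}.\]

\section{Critical sets}

We first isolate the finite sets on which the whole argument takes place.

\begin{definition}\label{critical}
Let $K\ge16$. A finite subset $T$ of a discrete Abelian group $\Gamma$ is \emph{$K$-critical} if
\begin{enumerate}
\item some homomorphism $\Gamma\to\Z$ takes the value $1$ on all of $T$;
\item $|B|\le K\qi(B)$ for every $B\subseteq T$, with equality for $B=T$;
\item $\qi(T)\ge K^4$.
\end{enumerate}
For such a set we always write
\[n=|T|,\qquad d=\qi(T)=\frac nK,\qquad b(x)=\frac1n\sum_{a\in T}a(x).\]
\end{definition}

Condition (i) implies that, for $P\in\Pol_T$ and real $t$, the polynomial $e^{it}P$ is a translate of $P$. In particular $\|P\|_\infty=\max\re P$. Moreover the quantity
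\[\Lambda(P)=\log\int_Ge^{\re P}\]
satisfies $\Lambda(e^{it}P)=\Lambda(P)$, and averaging over $t$ gives
\begin{equation}\label{bessel}
e^{\Lambda(P)}=\sum_{j\ge0}\frac1{4^j\,j!^2}\int_G|P|^{2j}.
\end{equation}

\begin{lemma}\label{extract}
Let $E\subseteq\Gamma$ be a non-Sidon set and $K_0\ge16$. Then there are a finite set $E_0\subset E$, a number $K\ge K_0$ and a $K$-critical set $T$, in some discrete Abelian group, such that $N_T=N_{E_0}$.
\end{lemma}

\begin{proof}
Passing from $E$ to $E\times\{1\}\subset\Gamma\times\Z$ does not alter supremum norms of polynomials, so $E\times\{1\}$ is not a Sidon set. By Theorem \ref{pisier} it has a finite non-empty subset $B$ with $|B|/\qi(B)\ge K_0$. Let $E_0\times\{1\}$ maximize this ratio among the non-empty subsets of $B$, and let $K$ be the maximum. Then $E_0\times\{1\}$ satisfies (i) and (ii) of Definition \ref{critical}.

Take an integer $m\ge K^4$, and let $T\subset(\Gamma\times\Z)^m$ consist of one copy of $E_0\times\{1\}$ in each coordinate. Since $\qi$ is additive over the copies, $T$ is $K$-critical. An element of $\Pol_T$ has the form $\sum_{k\le m}P_k(x_k)$, and its supremum norm is $\sum_k\|P_k\|_\infty$ because $\|P_k\|_\infty=\max\re P_k$. By \eqref{dual}, $A(T)$ is the $\ell_\infty$-sum of $m$ copies of $A(E_0)$. Hence $N_T=N_{E_0}$.
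\end{proof}

The next lemma collects what we need about critical sets. Statement (ii) is a variant of Chang's lemma \cite{Ch}, and the proof of (iv) is the random selection argument of Pisier \cite{P}.

\begin{lemma}\label{estimates}
Let $T$ be $K$-critical and $B\subseteq T$.
\begin{enumerate}
\item For $p\ge2$, $\|\sum_{a\in B}a\|_p\le C\sqrt{Kp|B|}$. In particular $\|b\|_p\le C\sqrt{p/d}$.
\item If $\nu,\nu'$ are probability measures of size at most $D$, where $D\ge1$, then
$\sum_{a\in B}[\nu_a,\nu']\le C\sqrt{KD|B|}$.
\item $0\le\Lambda(\lambda b)\le C\lambda^2/d$ for every $\lambda>0$.
\item $\Lambda(16d\,b)\ge2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove (i), partition $B$ into sets $B_1,B_2,\dots$ by repeatedly removing a largest quasi-independent subset. After $k$ steps at most $e^{-k/K}|B|$ elements remain. Grouping the indices in blocks of length $\lceil K\rceil$ and applying Cauchy--Schwarz in each block, we get
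\[\sum_k\sqrt{|B_k|}\le\sum_{l\ge0}\sqrt{2Ke^{-l}|B|}\le C\sqrt{K|B|}.\]
Now apply Theorem \ref{rudin} to each $B_k$.

For (ii), let $\Phi$ and $\Phi'$ be the polynomials with coefficients $\sqrt\nu$ and $\sqrt{\nu'}$. Then $\|\Phi\Phi'\|_1\le1$ and $\|\Phi\Phi'\|_\infty\le e^D$. H\"older's inequality gives
\[\sum_{a\in B}[\nu_a,\nu']=\int_G\Big(\sum_{a\in B}a\Big)\Phi\overline{\Phi'}\le e^{1/2}\Big\|\sum_{a\in B}a\Big\|_{2D},\]
and (i) applies.

By (i) and the inequality $j^j\le e^jj!$, the $j$-th term of \eqref{bessel} for $P=\lambda b$ is at most
\begin{equation}\label{term}
(C\lambda^2/d)^j/j!.
\end{equation}
This proves (iii).

For (iv), form a random set $S$ by keeping each element of $T$ independently with probability $4/K$. Write $|z|$ for the cardinality of the support of a relation $z$. If $z$ is a relation in $S$ with maximal support, then the remaining elements of $S$ are quasi-independent, so $|z|\ge|S|-d$. Summing over all the relations $z$ in $T$, we find
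\[2^{-d}\Big(1+\frac4K\Big)^n=\E\,2^{|S|-d}\le\sum_z\Big(\frac8K\Big)^{|z|}
=\int_G\prod_{a\in T}\Big(1+\frac{16}K\re a\Big)\le e^{\Lambda(16d\,b)}.\]
Since $n\log(1+4/K)\ge3d$, the statement follows.
\end{proof}

\section{Random products}

Throughout this section $T$ is $K$-critical. Given $0<\theta\le1/2$ and a positive integer $R$, choose $y=(y_1,\dots,y_R)\in G^R$ at random according to Haar measure, and consider the Riesz-type product
\begin{equation}\label{phi}
\phi_y(a)=\prod_{k=1}^R\big(1+i\theta\re a(y_k)\big),\qquad a\in T.
\end{equation}

\begin{lemma}\label{products}
Let $P\in\Pol_T$.
\begin{enumerate}
\item If $\widehat P\ge0$, then $(1+\theta^2/5)^RP(0)\le N_T(R)\,\E_y\|\phi_y\cdot P\|_\infty$.
\item $\displaystyle\E_y\Lambda(\phi_y\cdot P)\le\sum_{k=0}^R\binom Rk\Lambda(\theta^kP)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\phi_y|=e^{-if}\phi_y$ with $f(a)=\sum_k\arctan(\theta\re a(y_k))$. The power series of $\arctan$ shows that $\|f\|_{A(T)}\le R$. Hence, by \eqref{dual},
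\[\sum_a|\phi_y(a)|\widehat P(a)\le N_T(R)\|\phi_y\cdot P\|_\infty.\]
As $\sqrt{1+t}\ge1+2t/5$ on $[0,1]$ and $\int(\re a)^2=1/2$, we have $\E_y|\phi_y(a)|\ge(1+\theta^2/5)^R$. This gives (i).

If $R=1$, then
\[(\phi_y\cdot P)(x)=P(x)+\tfrac12\,i\theta P(x+y)+\tfrac12\,i\theta P(x-y).\]
For fixed $x$, the Cauchy--Schwarz inequality in the variable $y$ yields
\[\E_y\,e^{\re(\phi_y\cdot P)(x)}\le e^{\re P(x)}e^{\Lambda(\theta P)}.\]
Integrating in $x$ and using Jensen's inequality, we get $\E_y\Lambda(\phi_y\cdot P)\le\Lambda(P)+\Lambda(\theta P)$. For general $R$, apply this to the last factor of \eqref{phi} with $y_1,\dots,y_{R-1}$ fixed, and use induction.
\end{proof}

The products $\phi_y$ therefore give exponential growth, unless the upper bound in Lemma \ref{estimates}(iii) is almost attained at some small scale.

\begin{theorem}\label{alternative}
For each $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ such that, if $K$ is large enough in terms of $\varepsilon$, every $K$-critical set $T$ has one of the following properties.
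\begin{enumerate}
\item $N_T(R)\ge e^{c_\varepsilon R}$ for some $R\ge c_\varepsilon\log K$.
\item There is $\eta$ such that
\begin{equation}\label{gauss}
K^{-1}\le\eta\le K^{-1/2000}\qquad\text{and}\qquad\Lambda(16\eta d\,b)\ge\eta^{2+\varepsilon}d.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\theta=e^{-100/\varepsilon}$. Let $R$ be the largest integer for which $s=\theta^2R$ satisfies $\theta^{10s}\ge1/K$. Both $R$ and $s$ are comparable to $\log K$, with constants depending on $\varepsilon$. If $N_T(R)\ge e^{s/20}$ then (i) holds, so suppose that $N_T(R)<e^{s/20}$.

Let $P=16d\,b$, consider the probability density $\sigma=e^{\re P-\Lambda(P)}$, and put $\widetilde P(x)=\int P(x+z)\sigma(z)\,dz$. The Fourier coefficients of $\sigma$, and so those of $\widetilde P$, are non-negative. Also
\[\widetilde P(0)=\Lambda(P)+\int\sigma\log\sigma,\]
and both terms on the right are non-negative. Thus $\widetilde P(0)\ge2d$ by Lemma \ref{estimates}(iv). For each $x$, Jensen's inequality gives
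\[\re(\phi_y\cdot\widetilde P)(x)=\int\re(\phi_y\cdot P)(x+z)\,\sigma(z)\,dz\le\Lambda(\phi_y\cdot P)+\int\sigma\log\sigma,\]
whence $\|\phi_y\cdot\widetilde P\|_\infty\le\Lambda(\phi_y\cdot P)+\widetilde P(0)$. We apply Lemma \ref{products}(i) to $\widetilde P$ and Lemma \ref{products}(ii) to $P$. Since $(1+\theta^2/5)^R\ge e^{0.19s}$, we obtain for large $s$
\[\sum_{k=0}^R\binom Rk\Lambda(\theta^kP)\ge\widetilde P(0)\Big(\frac{(1+\theta^2/5)^R}{N_T(R)}-1\Big)\ge d\,e^{s/8}.\]

Write $\Lambda(\theta^kP)=\theta^{2k}d\,u_k$. Then $0\le u_k\le C$ by Lemma \ref{estimates}(iii), and the last inequality implies $\sum_ku_ks^k/k!\ge e^{s/8}$. On the other hand
\[\sum_{k\le s/100}\frac{s^k}{k!}\le(100e)^{s/100}\le e^{s/16}\qquad\text{and}\qquad\sum_{k\ge10s}\frac{s^k}{k!}\le\Big(\frac e{10}\Big)^{10s}\le1.\]
For large $s$, the indices $s/100<k<10s$ must then contribute at least $1$. As $\sum s^k/k!=e^s$, one of them satisfies $u_k\ge e^{-s}\ge e^{-100k}=\theta^{\varepsilon k}$. The number $\eta=\theta^k$ lies between $\theta^{10s}$ and $\theta^{s/100}$, and so it satisfies \eqref{gauss}.
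\end{proof}

\section{Approximate squares}

Let $\GG\subset T\times\Gamma$ be finite and non-empty. We denote by $(\ba,\bs)$ a uniformly distributed element of $\GG$. We denote by $\ba'$ a second element which, given $\bs$, is independent of $\ba$ and has the same conditional distribution. The sets $\{a\colon(a,s)\in\GG\}$ should be regarded as the rows of a square.

\begin{definition}\label{square}
Let $\kappa,\zeta>0$. We say that $T$ \emph{contains a $(\kappa,\zeta)$-square} if there are a set $\GG$ as above, an even integer $p\ge2$ and a probability measure $\nu$ of size at most $p$ such that
\begin{enumerate}
\item $[\nu_a,\nu_s]\ge\kappa$ for every $(a,s)\in\GG$;
\item $\PP(\ba=\ba')\le\zeta^2$;
\item $\big\|\sum_{a\in T}\PP(\ba=a)\,a\big\|_p\le\zeta$.
\end{enumerate}
\end{definition}

\begin{remark}
The model is a sum $T=B+B'$, with $\GG=\{(s+t,s)\colon s\in B,\ t\in B'\}$. Condition (ii) holds when $B'$ is large. Condition (i) holds when $\nu$ is uniform on a F{\o}lner set for $B'$. Condition (iii) holds when, in addition, $B$ is quasi-independent and sufficiently large. In the general definition the rows need not be translates of one another. They only have to consist, after translation, of weak almost periods of one measure of small size.
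\end{remark}

\begin{theorem}\label{squaregrowth}
Let $T$ be a $K$-critical set containing a $(\kappa,\zeta)$-square, and let $R$ be a positive integer with $4^{R+1}\zeta\le1$. Then
\[N_T(R)\ge\frac\kappa2\Big(\frac{21}{20}\Big)^R.\]
\end{theorem}

\begin{proof}
Define $P\in\Pol_T$ by $P(x)=\E\big([\nu_\ba,\nu_\bs]\,\ba(x)\big)$. Its coefficients are non-negative and $P(0)\ge\kappa$. By Lemma \ref{products}(i) with $\theta=1/2$, it suffices to prove that $\E_y\|\phi_y\cdot P\|_\infty\le2$. Put
\[\psi_y(a)=\prod_{k=1}^R\Big(1+\frac i2a(y_k)\Big)=\sum_{J\subseteq\{1,\dots,R\}}\Big(\frac i2\Big)^{|J|}a(y_J),\qquad y_J=\sum_{k\in J}y_k.\]
Then $\phi_y$ is the average of $\psi_{(\pm y_1,\dots,\pm y_R)}$ over all choices of signs, and changes of sign preserve Haar measure. So it is enough to show that $\E_y\|\psi_y\cdot P\|_\infty^2\le2$.

Let $\sigma=|\sum_\gamma\sqrt{\nu(\gamma)}\,\gamma|^2$. This is a probability density bounded by $e^p$, and $\int a\bar s\,\sigma=[\nu_a,\nu_s]$. For $x\in G$ let $V(x)=\E(\ba(x)\mid\bs)$, regarded as a vector in the Hilbert space of square-integrable functions of $\bs$. Then
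\[(\psi_y\cdot P)(x)=\int_G\E\big(\psi_y(\ba)\,\ba(x+z)\,\overline{\bs(z)}\big)\sigma(z)\,dz.\]
Conditioning on $\bs$ and applying Cauchy--Schwarz, we get
\begin{equation}\label{expand}
|(\psi_y\cdot P)(x)|^2\le\int_G\sum_{J,J'}\big|\langle V(x+z+y_J),V(x+z+y_{J'})\rangle\big|\,\sigma(z)\,dz.
\end{equation}
Observe that $y_J-y_{J'}$ is Haar distributed when $J\ne J'$.
\medskip

\emph{(1) The terms with $J=J'$.} Fix $w\in G$ and a value of $\bs$. The functions $e_J(a)=a(w+y_J)$ are unit vectors for the conditional distribution of $\ba$. The sum $\sum_J|\langle e_J,1\rangle|^2$ is at most the norm of their Gram matrix, and hence at most $1+\sum_{J\ne J'}|\langle e_J,e_{J'}\rangle|$. Averaging over $\bs$ gives
\[\sum_J\|V(w+y_J)\|^2\le1+\sum_{J\ne J'}\|V(y_J-y_{J'})\|.\]
The right-hand side does not depend on $w$. Since $\int\|V\|^2=\PP(\ba=\ba')\le\zeta^2$, its expectation in $y$ is at most $1+4^R\zeta$.
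\medskip

\emph{(2) The terms with $J\ne J'$.} By H\"older's inequality, such a term contributes to \eqref{expand} at most
\[e\Big(\int_G|\langle V(w+y_J),V(w+y_{J'})\rangle|^p\,dw\Big)^{1/p},\]
whatever $x$ is. The expectation of this in $y$ is at most $e$ times the norm in $L^p(G\times G)$ of
\[\langle V(w),V(w')\rangle=\E\big(\ba(w)\overline{\ba'(w')}\big).\]
For fixed $w'$ this is a polynomial in $w$ whose coefficient at $a$ has modulus at most $\PP(\ba=a)$. By \eqref{major} and Definition \ref{square}(iii), the norm is at most $\zeta$.
\medskip

Together, (1) and (2) give $\E_y\|\psi_y\cdot P\|_\infty^2\le1+(1+e)4^R\zeta\le2$.
\end{proof}

\section{Approximate squares in critical sets}

In this section $T$ is a $K$-critical set and $\eta$ satisfies \eqref{gauss}. Our aim is to find an approximate square in $T$.

We write $u\lessapprox v$ if $u\le\eta^{-C\varepsilon}v$ for an absolute constant $C$, and $u\approx v$ if $u\lessapprox v\lessapprox u$. These constants $C$ do not depend on $\varepsilon$, and only finitely many of them occur. We assume that $\varepsilon$ is small in terms of them, and then that $K$ is large, so that $\eta$ is small, in terms of $\varepsilon$. In particular, absolute constants and $\log(1/\eta)$ are $\lessapprox1$.

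Note that $d\ge\eta^{-4}$ and $n/d\le\eta^{-2000}$. The $j$-fold sumset $jT$ has at most $\binom{n+j-1}j\le(e+en/j)^j$ elements. Consequently,
\begin{equation}\label{sumset}
\log|jT|\lessapprox j\qquad\text{uniformly for }j\ge\eta^3d.
\end{equation}

The first lemma turns \eqref{gauss} into a statement about measures on $\Gamma$.

\begin{lemma}\label{absorb}
There are a set $T_1\subseteq T$ with $|T_1|\approx n$, a number $L$ with $\eta^{-1}\le L\le\eta^{-3}$, and probability measures $\tau,\tau'$ of size $\lessapprox d/L$, such that
\begin{equation}\label{dominate}
\sum_\gamma\big(\tau_a(\gamma)-L\tau'(\gamma)\big)_+\le\eta\qquad\text{for every }a\in T_1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta$ be the uniform measure on $T$, and put $m_j=\int|b|^{2j}=\|\beta^{*j}\|_2^2$ and $\lambda=16\eta d$. By \eqref{term}, if $\ell=\lceil C\eta^2d\rceil$ with $C$ large enough, the terms with $j>\ell$ in the series \eqref{bessel} for $\lambda b$ add up to at most $1$. Let $h=(m_\ell/m_{\ell-1})^{1/2}$. The sequence $(m_j)$ is log-convex and $m_0=1$, so $m_j\le h^{2j}$ for $j\le\ell$. Hence $e^{\Lambda(\lambda b)}\le e^{\lambda h}+1$, and \eqref{gauss} gives $h\gtrapprox\eta$.

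Consider the probability measures
\[\xi(\gamma)=\frac{\beta^{*(\ell-1)}(\gamma)^2}{m_{\ell-1}}\qquad\text{and}\qquad\xi'(\gamma)=\frac{\beta^{*\ell}(\gamma)^2}{m_\ell}.\]
By \eqref{sumset} they have size $\lessapprox\eta^2d$, and the average of $[\xi_a,\xi']$ over $a\in T$ is exactly $h$. Let $B=\{a\in T\colon[\xi_a,\xi']\ge h/2\}$. By Lemma \ref{estimates}(ii),
\[\frac{nh}2\le\sum_{a\in B}[\xi_a,\xi']\lessapprox\eta\sqrt{n|B|},\]
so that $|B|\approx n$.

Fix $a\in B$. The points $\gamma$ at which one of $\xi_a(\gamma)$, $\xi'(\gamma)$ exceeds $\eta^{-3}$ times the other contribute at most $2\eta^{3/2}\le h/4$ to $[\xi_a,\xi']$. The remaining points of the common support are covered by $O(\log(1/\eta))$ classes of the form
\[Q/2\le\xi_a/\xi'<Q\qquad\text{or}\qquad Q/2\le\xi'/\xi_a<Q,\]
where $Q$ is a power of two with $2\le Q\le2\eta^{-3}$. One class contributes $\gtrapprox\eta$. Choose $T_1\subseteq B$ with $|T_1|\approx n$ on which this class has the same form and the same $Q$. We may assume it has the first form. Otherwise we replace the pair $\xi(\gamma),\xi'(\gamma)$ by the pair $\xi'(-\gamma),\xi(-\gamma)$, and the substitution $\gamma\mapsto a-\gamma$ exchanges the two forms.

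On that class $\sqrt{\xi_a\xi'}\le\sqrt{2/Q}\,\xi_a$. So there is $\delta\approx\eta\sqrt Q$, with $\delta\le1$, such that
\[\xi_a\big(\{\gamma\colon\xi_a(\gamma)\le Q\xi'(\gamma)\}\big)\ge\delta\qquad\text{for every }a\in T_1.\]
Now put
\[m=\lceil\delta^{-1}\log(1/\eta)\rceil,\qquad\tau=\xi^{*m},\qquad\tau'=\xi^{*(m-1)}*\xi',\qquad L=mQ.\]
Decreasing $\delta$ if necessary, we may suppose $\delta\le\eta\sqrt Q$. Then $L\approx\sqrt Q/\eta$ and $\eta^{-1}\le L\le\eta^{-3}$. The sizes of $\tau$ and $\tau'$ are $\lessapprox m\eta^2d\approx d/L$.

To check \eqref{dominate}, let $Y_1,\dots,Y_m$ be independent with law $\xi$, and call an index $k$ good if $\xi(Y_k)\le Q\xi'(Y_k+a)$. The probability that no index is good is at most $(1-\delta)^m\le\eta$. For each $k$ and $\gamma$,
\[\PP(k\text{ is good and }a+Y_1+\dots+Y_m=\gamma)\le Q\tau'(\gamma).\]
Summing over $k$ finishes the proof.
\end{proof}

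We now run a random walk on $T_1$. Let $n_1=|T_1|$ and let $\mu$ be the uniform measure on $T_1$. Take independent random variables $Y,X_1,X_2,\dots$, where $Y$ has law $\tau$ and each $X_k$ has law $\mu$. Put
\[S_j=X_1+\dots+X_j\qquad\text{and}\qquad W_j=Y+S_j.\]
Fix an integer $q_0\approx d/L$ which is at least $d/L$ and at least the sizes of $\tau$ and $\tau'$. For $j\ge q_0$ define
\[\nu^{(j)}=\tau*\mu^{*(j-1)},\qquad\omega^{(j)}=\tfrac12\big(\tau*\mu^{*j}+\tau'*\mu^{*(j-1)}\big),\qquad\rho_j=\frac{\nu^{(j)}_{X_1}(W_j)}{\omega^{(j)}(W_j)}.\]
Thus $\nu^{(j)}_a$ is the law of $W_j$ given $X_1=a$, and the law of $W_j$ is at most $2\omega^{(j)}$. By \eqref{sumset}, both $\nu^{(j)}$ and $\omega^{(j)}$ have size $\lessapprox j$. Convolving \eqref{dominate} with $\mu^{*(j-1)}$, we see that
\begin{equation}\label{upper}
\sum_\gamma\big(\nu^{(j)}_a(\gamma)-2L\omega^{(j)}(\gamma)\big)_+\le\eta\qquad\text{for every }a\in T_1.
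\end{equation}
Lemma \ref{estimates}(ii) gives, uniformly in $j\ge q_0$,
\begin{equation}\label{lower}
\E\rho_j^{-1/2}=\frac1{n_1}\sum_{a\in T_1}[\nu^{(j)}_a,\omega^{(j)}]\lessapprox\sqrt{j/d}.
\end{equation}

Inequality \eqref{upper} limits how much $W_j$ reveals about $X_1$. The next lemma shows that a similar limit holds without the summand $Y$. We use Shannon entropy $H$ and mutual information $I$, together with an observation of Kaimanovich and Vershik \cite{KV}: the increments
\[H(W_j)-H(W_{j-1})=I(X_1;W_j)\]
do not increase with $j$, and the same holds for $S_j$. This is an instance of the data processing inequality.

\begin{lemma}\label{hidden}
There are an integer $q\ge q_0$ and a number $L_1\ge L$, with $q\approx d/L$ and $L_1\approx L$, such that the random variables $r_a=n_1\PP(X_1=a\mid S_q)$, $a\in T_1$, satisfy
\[\PP(r_{X_1}\le L_1)\ge3/4.\]
\end{lemma}

\begin{proof}
We first estimate $I(X_1;W_{q_0})$. Write $\rho=\rho_{q_0}$, and let $Z_a$ be the number of $k\le q_0$ with $X_k=a$. By symmetry $\PP(X_1=a\mid W_{q_0})=\E(Z_a\mid W_{q_0})/q_0$. Hence
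\[\E\rho\le2n_1\sum_a\E\,\PP(X_1=a\mid W_{q_0})^2\le\frac{2n_1}{q_0^2}\sum_a\E Z_a^2\le2\Big(1+\frac{n_1}{q_0}\Big)\le\eta^{-C}.\]
By \eqref{upper}, the probability $t=\PP(\rho>4L)$ is at most $2\eta$. Replacing the law of $W_{q_0}$ by $\omega^{(q_0)}$ in the definition of mutual information can only increase its value. Applying Jensen's inequality on the event $\{\rho>4L\}$, we get
\[I(X_1;W_{q_0})\le\E\log\rho\le\log(4L)+t\log(\E\rho/t)\le\log L+2.\]

By \eqref{sumset} there is an integer $q\approx d/L$ with $q\ge q_0$ and $q\ge H(W_{q_0})$. The monotonicity of the increments gives
\[q\,I(X_1;S_q)\le H(S_q)\le H(W_{q_0+q})\le H(W_{q_0})+q\,I(X_1;W_{q_0}).\]
Since $I(X_1;S_q)=\E\log r_{X_1}$, the variable $U=\log(r_{X_1}/L)$ satisfies $\E U\le3$.

On the other hand, Lemma \ref{estimates}(ii) and \eqref{sumset} give
\[\E e^{-U/2}=\frac{\sqrt L}{n_1}\sum_{a\in T_1}\big[(\mu^{*(q-1)})_a,\mu^{*q}\big]\lessapprox\sqrt{Lq/d}\lessapprox1.\]
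Therefore $\E U_-\le2\log(1+\E e^{-U/2})\le C\varepsilon\log(1/\eta)$. It follows that $\E U_+\le C\varepsilon\log(1/\eta)$, and by Markov's inequality we may take $L_1=\eta^{-4C\varepsilon}L$.
\end{proof}

So a walk of $q$ steps leaves many candidates for its first step. By \eqref{lower}, the number of candidates grows at most about linearly when the walk is made longer. We shall deduce that most candidates are produced by single steps of the walk.

\begin{theorem}\label{findsquare}
The set $T$ contains a $(\kappa,\eta^{1/4})$-square with $\kappa\approx1$.
\end{theorem}

\begin{proof}
By \eqref{lower} there is $L_2\le L$, with $L_2\approx L$, such that $\E\rho_{Mq}^{-1/2}\le\frac14\sqrt{M/L_2}$ for every integer $M\ge1$. We now fix
\[M=\lceil128L_1/L_2\rceil,\qquad j=Mq,\qquad\alpha=2M/L_2,\]
and write $\nu=\nu^{(j)}$ and $\omega=\omega^{(j)}$. Then $M\approx1$ and $\alpha\lessapprox\eta$, so that
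\begin{equation}\label{param}
\alpha\le M^{-4},\qquad\eta\le M^{-4},\qquad L_1\alpha\le M^2/64,\qquad\alpha/j\approx1/d.
\end{equation}
For $a\in T_1$ let $B_a=\{\gamma\colon2\omega(\gamma)\le\alpha\nu_a(\gamma)\}$. Then $\PP(W_j\in B_a)\le\alpha$ for every $a$. By Markov's inequality,
\[\PP(W_j\in B_{X_1})=\PP(\rho_j\ge L_2/M)\ge3/4.\]

\emph{(1) Two correlated functions.} For $a\in T_1$ put
\[f_a=\PP(W_j\in B_a\mid X_1,\dots,X_j)\qquad\text{and}\qquad g_a=r_a1_{\{r_a\le L_1\}}.\]
The function $f_a$ is symmetric in $X_1,\dots,X_j$, has values in $[0,1]$, and $\E f_a\le\alpha$. The function $g_a$ depends only on $X_1,\dots,X_q$, with $\E g_a\le1$ and $\E g_a^2\le L_1$. Since $X_1$ and $W_j$ are conditionally independent given $S_q$, Lemma \ref{hidden} gives
\begin{equation}\label{corr}
\frac1{n_1}\sum_{a\in T_1}\E(f_ag_a)=\PP\big(r_{X_1}\le L_1\text{ and }W_j\in B_{X_1}\big)\ge\frac12.
\end{equation}

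\emph{(2) The correlation comes from single steps.} Consider the orthogonal decomposition $f_a=\sum_{J\subseteq\{1,\dots,j\}}f_{a,J}$ of Hoeffding \cite{H}. Here $f_{a,J}$ depends only on the $X_k$ with $k\in J$, and has mean zero in each of them. We have $f_{a,\emptyset}=\E f_a$ and $f_{a,\{k\}}=\Delta(a,X_k)$, where
\[\Delta(a,s)=\nu_s(B_a)-\E f_a.\]
Put $v_a=j\,\E\Delta(a,X_1)^2$, so that $v_a\le\E f_a^2\le\alpha$.

Only the sets $J\subseteq\{1,\dots,q\}$ contribute to $\E(f_ag_a)$. By symmetry $\|f_{a,J}\|_2$ depends only on $|J|$, and $\binom qk/\binom jk\le M^{-k}$. So these sets carry a squared norm of $v_a/M$ for $|J|=1$, and of at most $\alpha/M^2$ for $|J|\ge2$. By Cauchy--Schwarz and \eqref{param},
\[\E(f_ag_a)\le\alpha+\sqrt{L_1v_a/M}+\sqrt{L_1\alpha}/M\le\tfrac14+\sqrt{L_1v_a/M}.\]
Comparing with \eqref{corr}, we obtain
\begin{equation}\label{levelone}
\frac1{n_1}\sum_{a\in T_1}v_a\ge\frac M{16L_1}\ge\frac{4\alpha}M.
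\end{equation}

\emph{(3) Small values of $\Delta$ are negligible.} Let
\[\GG=\{(a,s)\in T_1\times T_1\colon|\Delta(a,s)|>M^{-2}\}.\]
Fix $a$. Define $u(s)=\Delta(a,s)$ if $(a,s)\notin\GG$, and $u(s)=0$ otherwise. Put
\[w=j\,\E u(X_1)^2\le\alpha\qquad\text{and}\qquad Z=\sum_{k=1}^j\big(u(X_k)-\E u(X_k)\big).\]
As $\E\Delta(a,X_1)=0$, we have $\E(f_aZ)=w$. By independence $\E Z^4\le3w^2+4M^{-4}w\le7M^{-4}w$. H\"older's inequality now gives
\[w^4\le\big(\E f_a^{4/3}\big)^3\,\E Z^4\le7\alpha^3M^{-4}w,\]
and so $w\le\alpha/M$.

In view of \eqref{levelone}, and because $|\Delta|\le1$, we conclude that $j|\GG|/n_1^2\ge3\alpha/M$. Also, since $v_a\le\alpha$, each $a$ is the first coordinate of at most $M^4n_1\alpha/j$ pairs in $\GG$. By \eqref{param}, this means that
\begin{equation}\label{degrees}
|\GG|\gtrapprox Kn\qquad\text{and}\qquad|\{s\colon(a,s)\in\GG\}|\lessapprox K\quad\text{for every }a.
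\end{equation}

\emph{(4) $\GG$ and $\nu$ form a square.} Let $(a,s)\in\GG$. Since $\Delta\ge-\alpha$, we have $\Delta(a,s)>M^{-2}$, and hence $\nu_s(B_a)>M^{-2}$. By \eqref{upper},
\[\sum_{\gamma\in B_a}\min\big(\nu_s(\gamma),2L\omega(\gamma)\big)\ge M^{-2}-\eta\ge\tfrac12M^{-2}.\]
On $B_a$ we have $2L\omega\le L\alpha\nu_a$, and $1\le L\alpha\lessapprox1$. Therefore
\[[\nu_a,\nu_s]\ge\sum_\gamma\min\big(\nu_a(\gamma),\nu_s(\gamma)\big)\ge\frac1{2M^2L\alpha}.\]
This is condition (i) of Definition \ref{square}, with $\kappa=(2M^2L\alpha)^{-1}\approx1$.

By \eqref{degrees}, $\PP(\ba=\ba')\le n/|\GG|\lessapprox1/K\le\eta$, which gives condition (ii).

Finally, the size of $\nu$ is $\lessapprox j\approx d/L\le\eta d$, so it is bounded by an even integer $p\lessapprox\eta d$. By \eqref{degrees}, $\PP(\ba=a)\lessapprox1/n$ for every $a$. Then \eqref{major} and Lemma \ref{estimates}(i) give
\[\Big\|\sum_a\PP(\ba=a)\,a\Big\|_p\lessapprox\|b\|_p\lessapprox\sqrt\eta,\]
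and condition (iii) follows.
\end{proof}

\section{The dichotomy}

The two sources of exponential growth can now be combined.

\begin{theorem}\label{finite}
There are absolute constants $c>0$ and $K_0$ such that every $K$-critical set $T$ with $K\ge K_0$ satisfies
\[N_T(r)\ge e^{cr}\qquad\text{for }0<r\le c\log K.\]
\end{theorem}

\begin{proof}
Fix an absolute $\varepsilon>0$ small enough for Section 5 and for the estimate below, and apply Theorem \ref{alternative}. Suppose its second alternative holds. Let $R$ be the largest integer with $4^{R+1}\eta^{1/4}\le1$. For large $K$ we have $R\ge\frac16\log(1/\eta)\ge\frac1{12000}\log K$. Theorems \ref{findsquare} and \ref{squaregrowth} give
\[N_T(R)\ge\eta^{C\varepsilon}(21/20)^R\ge e^{-6C\varepsilon R}(21/20)^R\ge e^{R/30}.\]
So, under either alternative, there are an absolute $c_1>0$ and some $R\ge c_1\log K$ with $N_T(R)\ge e^{c_1R}$. If $0<r\le R$, then \eqref{submult} yields $N_T(R)\le N_T(r)^{\lceil R/r\rceil}\le N_T(r)^{2R/r}$. We may thus take $c=c_1/2$.
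\end{proof}

\begin{theorem}\label{growth}
Let $c$ be the constant of Theorem \ref{finite}. If $E$ is a non-Sidon subset of a discrete Abelian group, then $N_E(r)\ge e^{cr}$ for every $r>0$.
\end{theorem}

\begin{proof}
Given $r$, apply Theorem \ref{finite} to a critical set provided by Lemma \ref{extract} with $K\ge\max(K_0,e^{r/c})$.
\end{proof}

The passage from exponential growth to analyticity is the classical argument of \cite{K58} and \cite{HKKR}. We include it for completeness. No regularity of $F$ is assumed.

\begin{theorem}\label{dichotomy}
Let $E$ be a non-Sidon subset of a discrete Abelian group $\Gamma$. Let $F\colon[-1,1]\to\C$ be such that $F\circ f\in B(E)$ for every $f\in A(E)$ with values in $[-1,1]$. Then $F$ is real-analytic in a neighbourhood of $0$. In particular, $E$ is a set of analyticity.
\end{theorem}

\begin{proof}
\emph{(1) $F$ operates boundedly off a finite set.} We claim that there are a finite set $S$ and numbers $0<\delta\le1$ and $M$ such that
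\begin{equation}\label{bounded}
\|F\circ f\|_{A(T)}\le M
\end{equation}
whenever $T\subset E\setminus S$ is finite and $f$ is real with $\|f\|_{A(T)}\le\delta$.

Recall that every finite subset of $\Gamma$ has a local unit, that is, a finitely supported real function of norm at most $2$ in $A(\Gamma)$ which equals $1$ on the set \cite[Section 2.6]{R}. Suppose the claim fails. We construct finite sets $T_m\subset E$ and finitely supported real functions $g_m$ by recursion. Let $k$ be a local unit for $T_1\cup\dots\cup T_{m-1}$. Choose $T_m$ disjoint from the supports of $k,g_1,\dots,g_{m-1}$, and a real function $f_m$ on $T_m$, with
\[\|f_m\|_{A(T_m)}\le2^{-m-4}\qquad\text{and}\qquad\|F\circ f_m\|_{A(T_m)}\ge m.\]
Extend $f_m$ to a real element of $A(\Gamma)$ of norm at most $2^{-m-3}$. Multiply it by $1-k$ and by a local unit for $T_m$, and call the result $g_m$. Then $\|g_m\|_{A(\Gamma)}\le2^{-m}$. The function $g=\sum_mg_m$ lies in $A(\Gamma)$, has values in $[-1,1]$ and agrees with $f_m$ on $T_m$. Hence $\|F\circ g\|_{B(E)}\ge m$ for all $m$, a contradiction.
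\medskip

Put $\Phi(t)=F(\delta e^{-1}\sin t)$. By \eqref{bounded},
\begin{equation}\label{Phi}
\|\Phi(f+t)\|_{A(T)}\le M
\end{equation}
for all real $t$, all finite $T\subset E\setminus S$ and all real $f$ with $\|f\|_{A(T)}\le1$. The union of a Sidon set and a finite set is a Sidon set, so $E\setminus S$ is not a Sidon set.
\medskip

\emph{(2) $\Phi$ is continuous.} The numbers $J=\|1_{T'}\|_{A(T)}$, for finite non-empty sets $T'\subseteq T\subset E\setminus S$, are unbounded. Otherwise convexity would make $E\setminus S$ a Sidon set. If $|t-t'|\le1/J$, we apply \eqref{Phi} to $f=0$ and to $f=(t'-t)1_{T'}$, and find that $|\Phi(t')-\Phi(t)|\le2M/J$.
\medskip

\emph{(3) $\Phi$ is analytic.} For $f$ as in \eqref{Phi} and $l\in\Z$,
\[\widehat\Phi(l)\,e^{ilf}=\frac1{2\pi}\int_0^{2\pi}\Phi(f+t)e^{-ilt}\,dt.\]
Thus $|\widehat\Phi(l)|\,N_{E\setminus S}(|l|)\le M$, and Theorem \ref{growth} gives $|\widehat\Phi(l)|\le Me^{-c|l|}$. The continuous function $\Phi$ is therefore real-analytic, and so is $F$ on $(-\delta/e,\delta/e)$.
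\end{proof}

\begin{corollary}
For an infinite subset $E$ of a discrete Abelian group, the following are equivalent.
\begin{itemize}
\item[(1)] $E$ is a Sidon set.
\item[(2)] Some function that is not real-analytic near $0$ operates on $A(E)$.
\item[(3)] Some function that is not real-analytic near $0$ operates on $B(E)$.
\item[(4)] $N_E(r)<e^{cr}$ for some $r>0$, where $c$ is the constant of Theorem \ref{finite}.
\end{itemize}
\end{corollary}

\begin{proof}
If $E$ is a Sidon set, then $t\mapsto|t|$ operates on both algebras and $N_E$ is bounded. If it is not, Theorem \ref{dichotomy} excludes (2) and (3), and Theorem \ref{growth} excludes (4).
\end{proof}

\begin{remark}
The dichotomy problem has also been posed for compact subsets of the circle, with Helson sets in place of Sidon sets. We do not settle that version. A compact set can fail to be a Helson set even though its finite subsets have uniformly bounded Sidon constants, and Lemma \ref{extract} then does not apply.
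\end{remark}

\end{document}
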